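\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\B}{\mathbf B}
\newcommand{\so}{\mathcal O}
\newcommand{\sh}{\mathcal H}
\newcommand{\sk}{\mathcal K}
\newcommand{\sa}{\mathcal A}
\newcommand{\sd}{\mathcal D}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\eet}{\text{\'et}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Flat connections on proper rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a smooth proper rigid space over a complete algebraically closed extension of $\Q_p$. We prove that the first de Rham cohomology group of a vector bundle with integrable connection on $X$ has dimension at most a constant times the rank. Nothing is assumed about the algebraicity or the reduction of $X$. The proof rests on a Harnack inequality for the growth of formal solutions that is uniform in the connection. As applications, we bound the number of generators of differential Galois groups on $X$ in terms of their groups of components, and we bound the first \'etale cohomology of de Rham local systems linearly in the rank.
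\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $X$ be a connected, smooth and proper rigid analytic space over $C$, of dimension $d\geq 1$. A \emph{flat bundle} is a vector bundle with an integrable connection. A \emph{ball} in $X$ is an affinoid domain together with an isomorphism onto the closed unit polydisc of dimension $d$.

\subsection{Statement of the main results}
\subsubsection{A uniform finiteness theorem}
Colmez and Nizio\l{} \cite{CN} proved the semistable conjecture for proper formal schemes that need not be algebraic. Their main global input is Scholze's theorem \cite{Sch} that the $p$-adic \'etale cohomology of a smooth proper rigid space is finite dimensional. These results suggest that such a space has the finiteness properties of a compact complex manifold.

For a compact manifold, finiteness is uniform in the coefficients. A triangulation shows that the fundamental group is finitely generated, and that the Betti numbers of a local system are bounded by a constant times its rank. If $X$ is algebraic, the Lefschetz principle and the Riemann--Hilbert correspondence carry these statements over to $X$ and to its flat bundles. (For bounds on open varieties, where irregularity enters, see \cite{HT}.) A general $X$ has no complex model and may contain no curve, and the finiteness theorems of Kiehl \cite{Ki} and Scholze treat one coefficient object at a time. Our main result is the uniform statement for flat bundles, in degree one.

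\begin{theorem}\label{main}
There is an integer $c(X)$ such that, for every flat bundle $E$ on $X$,
$$\dim_C H^1_{\dr}(X,E)\leq c(X)\,\rk E.$$
\end{theorem}

One cannot expect to get this from the Hodge cohomology of the underlying bundle: for opers of rank $r$ on a curve of genus at least $2$, the dimension of $H^0(X,E\otimes\Omega^1)$ grows like $r^2$. Nor can one add up local bounds. Because of Liouville exponents, even the overconvergent de Rham cohomology of an annulus can have infinite dimension.

\subsubsection{A Harnack inequality}
Let $B\subset X$ be a ball. The \emph{generic radius of convergence} $R_B(E)$ is the largest $\rho\leq 1$ such that the formal horizontal sections of $E$, at every point of $B$ with values in a complete extension of $C$, converge on the open polydisc of radius $\rho$. Such radii are studied in \cite{Ke} for curves and in \cite{BDV} in any dimension. They can be arbitrarily small. On a proper space, however, they cannot be much smaller in one place than in another.

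\begin{theorem}\label{radii}
For any two balls $B,B'\subset X$ there is a constant $c(B,B')$ such that
$$|\log R_B(E)-\log R_{B'}(E)|\leq c(B,B')$$
for every flat bundle $E$ on $X$, of any rank.
\end{theorem}

In particular, a finite \'etale cover of $X$ that splits over $B$ splits over all open polydiscs of a fixed radius in $B'$, whatever its degree. For Theorem \ref{main} we need the analogous inequality for a determinant that takes all the solutions into account. Both are cases of Theorem \ref{harnack} below.

\subsubsection{Fundamental groups and \'etale cohomology}
After the choice of a point of $X(C)$, flat bundles on $X$ form a neutral Tannakian category over $C$. The group of the subcategory generated by $E$ is the \emph{differential Galois group} of $E$.

\begin{corollary}\label{galois}
Let $G$ be the differential Galois group of a flat bundle on $X$.

{\rm (i)} If $G/G^\circ$ is generated by $n$ elements, then $G(C)$ has a Zariski dense subgroup generated by $n+c(X)+3$ elements.

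{\rm (ii)} The group $G/G^\circ$ is a quotient of $\pi_1^{\eet}(X)$. If its order is prime to $p$, the number $n$ can be bounded in terms of $X$ alone.
\end{corollary}

\begin{corollary}\label{etale}
{\rm (i)} For every finite \'etale cover $Y\to X$, we have $\dim H^1_{\dr}(Y)\leq c(X)\deg(Y/X)$.

{\rm (ii)} Suppose that $C=\widehat{\overline K}$, where $K$ is a complete discretely valued extension of $\Q_p$ with perfect residue field, and that $X$ comes from a smooth proper space $X_K$ over $K$. Then, for every de Rham $\Z_p$-local system $\mathbb L$ on $X_K$,
$$\dim_{\Q_p}H^1_{\eet}(X,\mathbb L)[1/p]\leq c(X)\,\rk\mathbb L.$$
\end{corollary}

Part (ii) applies, for example, to the generic fibres of the proper semistable formal schemes of \cite{CN}.

\begin{remark}
The question behind this paper is whether $\pi_1^{\eet}(X)$ is topologically finitely generated. It is recorded by Achinger, H\"ubner, Lara and Stix \cite{AHLS}, who learned it from Zavyalov and who prove finite generation of the tame quotient. We fall short of answering it, and our results are narrower in scope than those of \cite{CN}. Corollary \ref{galois} reduces the analogous question for differential Galois groups to the \'etale one. Our method gives nothing for $p$-torsion coefficients or in degree $2$, and $c(X)$ is not explicit.
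\end{remark}

\subsection{Sketch of the proofs of the main results}
\subsubsection{Growth of solutions}
Let $r=\rk E$. The Taylor coefficients of order $\leq m$ of the formal horizontal sections at a point $x$ form a matrix with $r$ columns. Let $\Phi_m(x)$ be the logarithm of the largest absolute value of its $r\times r$ minors. It is a finite order substitute for the sum of the logarithms of the inverse subsidiary radii, whose subharmonicity on curves \cite[Ch.~11]{Ke} suggested the definition.

The minors are analytic functions of $x$. A change of coordinates changes $\Phi_m$ by at most $crm$, with $c$ independent of $E$, plus a term that depends on $E$ but not on $m$. We start from a point where $\Phi_m$ is maximal and apply a two-constants theorem along a chain of charts. This shows that the maximum of $\Phi_m$ on any fixed ball is within $crm$ of its maximum on $X$, again up to a term independent of $m$. The scheme is familiar from doubling estimates on compact manifolds \cite{DF}.

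\subsubsection{Approximate splittings}
Let $E'$ be the universal extension of $H\otimes\so_X$ by $E$, where $H=H^1_{\dr}(X,E)$. Our charts are finite \'etale over the polydisc, so we can push everything forward to the polydisc. There, the difference between the functions $\Phi_m$ of $E'$ and of $E$ measures how hard it is to split the extension to order $m$.

At the Gauss point this difference is $o(m)$, by an argument of Dwork and Robba. The maximum principle and the Harnack inequality then bound it by $crm$ at a suitable interior point. Hence, on a subspace of $H$ of codimension $O(r)$, the extension has local splittings of slow growth that are horizontal up to an exponentially small error. After $O(r)$ further linear conditions they also glue up to an exponentially small error. Since $H$ is separated, the remaining subspace is zero for large $m$.

\subsubsection{Notation and conventions}
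We work with Berkovich spaces \cite{Ber}. Affinoids are strictly affinoid, and radii of closed polydiscs lie in $|C^*|$. Properness means that $X$ is compact, separated and without boundary \cite{Te}. We write $\B(\rho)$ for the closed polydisc of dimension $d$ and radius $\rho$, with coordinates $T=(T_1,\dots,T_d)$ and Gauss point $\eta_\rho$, and we put $\B=\B(1)$. Vector bundles on $\B$ are free \cite{Lu}. The supremum of $|f|$ on a set $Z$ is denoted by $|f|_Z$. We put $\partial^{[\alpha]}=\partial^\alpha/\alpha!$ and $\nabla^{[\alpha]}=\nabla^\alpha/\alpha!$. For lattices $\Lambda\subset\Lambda'$ over a valuation ring, $[\Lambda':\Lambda]\geq 1$ is the inverse of the absolute value of the determinant of the inclusion.

The letter $c$ denotes constants that do not depend on the flat bundle. The symbol $O_E(1)$ denotes a quantity that is bounded independently of $m$ and of the point considered, by a bound that may depend on $E$ and on the generators chosen for it.

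\section{Charts and the two-constants theorem}
This section contains the function theory that we need. Connections play no role in it.

\subsection{Charts}
\begin{definition}
A \emph{chart} is an affinoid domain $V\subset X$ with a finite \'etale map $g:V\to\B$. We put $V(\rho)=g^{-1}(\B(\rho))$ and $V^\circ=\bigcup_{\rho<1}V(\rho)$.
\end{definition}

The space $V^\circ$ is finite over the open polydisc. So it has no boundary, it is open in $X$, and it has finitely many connected components. The next lemma is a variant of a construction of Achinger \cite{Ach}; see also \cite[Cor.~D.5]{Za}.

\begin{lemma}\label{charts}
Every neighbourhood of a point $x\in X$ contains a chart $V$ with $x\in V^\circ$.
\end{lemma}
\begin{proof}
Take a small affinoid neighbourhood $V$ of $x$ with functions $z_1,\dots,z_d$ whose differentials form a basis of $\Omega^1_V$. Rescale them so that $|z_i|_V<1$. Let $h:V\to\B$ be a Noether normalization. Since $X$ has no boundary, $x$ is an interior point of $V$, so it reduces to a closed point of the reduction of $V$ \cite[\S2.5]{Ber}. After a translation we may therefore assume that $|h_i(x)|<1$ for all $i$.

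Let $N$ be a power of $p$ such that $|N\,\partial h_i/\partial z_j|_V<1$ for all $i,j$, and put $g_i=h_i^N+z_i$. The matrix $(\partial g_i/\partial z_j)$ is invertible, so $g$ is \'etale. A map of affinoids is finite if and only if its reduction is \cite[6.3.5, Th.~1]{BGR}. As $g_i$ and $h_i^N$ have the same reduction, $g$ is finite. Finally, $|g_i(x)|<1$.
\end{proof}

\begin{lemma}\label{connected}
Let $V$ be a chart, $W$ a connected component of $V^\circ$, and $C'$ a complete extension of $C$.

{\rm (i)} The space $W_{C'}$ is connected.

{\rm (ii)} Let $a\in\B(C')$ lie over $\eta_1$. Let $Y$ be the pullback of $W_{C'}$ to the open unit disc along $s\mapsto sa$. Then $Y$ is connected.
\end{lemma}
\begin{proof}
We prove (ii). Let $e$ be an idempotent on $Y$, extended by zero to the pullback of $V^\circ$. The fibre $g^{-1}(0)$ consists of $C$-points. So the restriction of $e$ to it lifts uniquely to an idempotent $\hat e$ of $\so(V)\otimes_{\so(\B)}C[[T]]$. In a basis of $\so(V)$ over $\so(\B)$, write $\hat e=\sum e_\alpha T^\alpha$, where the $e_\alpha$ are vectors with entries in $C$.

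By uniqueness, the Taylor expansion of $e$ is $\hat e(sa)$. Its coefficient of $s^k$ has norm $\max_{|\alpha|=k}|e_\alpha|$, because $a$ lies over $\eta_1$. Hence $\hat e$ converges on the open unit polydisc. It defines an idempotent on $V^\circ$, which is constant on $W$. So $e$ is constant on the fibre of $Y$ over $0$. Every connected component of $Y$ meets this fibre, so $e$ is constant.

The proof of (i) is the same, the Taylor expansion of $e$ now being $\hat e$ itself.
\end{proof}

\subsection{The two-constants theorem}
The following is the analogue of the classical two-constants theorem. It is close to Izumi's inequality \cite{Iz}.

\begin{proposition}\label{two}
Let $V$ be a chart, $W$ a connected component of $V^\circ$, $Z\subset W$ a compact set, and $O\subset W$ a non-empty open set. There exists $\theta\in(0,1]$ such that
$$|f|_Z\leq |f|_O^{\theta}\,|f|_V^{1-\theta}\qquad\text{for all }f\in\so(V).$$
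\end{proposition}
\begin{proof}
After a translation, $O$ contains a $C$-point above $0$. Choose $\rho<1$ with $Z\subset V(\rho)$. Let $Y$ be the connected smooth curve of Lemma \ref{connected}, with $C'$ algebraically closed. Let $x_1,\dots,x_n$ be the points of $Y$ above the Gauss point of the disc of radius $\rho$.

This Gauss point maps to $\eta_\rho$. So the images of the $x_k$ are all the points of $W$ above $\eta_\rho$, and these form the Shilov boundary of $W\cap V(\rho)$. Hence $|f|_Z\leq\max_k|f(x_k)|$. Choose also a point $y\in Y$ of type 2 that maps into $O$.

Join each $x_k$ to $y$ by a path in $Y$. Choose $\rho'<1$ such that these paths lie over $|s|<\rho'$, and let $Y'$ be the part of $Y$ over $|s|\leq\rho'$. We use two standard facts on curves (see \cite{Th}):
\begin{itemize}
\item By semistable reduction, $Y'$ contains a finite metric graph $\Gamma$ whose vertices include the $x_k$, $y$ and the boundary $\partial Y'$, whose edges are skeleta of open annuli, and whose complement is a disjoint union of open discs.
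\item If $f$ is a non-zero function on $Y$, then $v=\log|f|$ is convex on each edge. At a vertex outside $\partial Y'$, its outgoing slopes in all directions add up to zero.
\end{itemize}

We may assume that $|f|_V=1$ and that $f$ is not zero on $Y$. Then $v\leq0$. Let $z\notin\partial Y'$ be a vertex. The slope of $v$ into an open disc is $\leq 0$, so the slopes along the edges $e$ leaving $z$ have sum $\geq0$. If $e$ has length $\ell_e$ and other end $z_e$, convexity gives
$$\sum_e\frac{v(z_e)-v(z)}{\ell_e}\geq 0.$$
Since $v\leq0$, it follows that $v(z)\leq\theta_0\,v(z_e)$ for every $e$, where $\theta_0\in(0,1]$ depends only on $\Gamma$. Each $x_k$ is joined to $y$ by a path in $\Gamma$ that avoids $\partial Y'$. If these paths have at most $N$ edges, then $v(x_k)\leq\theta_0^Nv(y)\leq\theta_0^N\log|f|_O$. We take $\theta=\theta_0^N$.
\end{proof}

\section{Jets of horizontal sections}
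In this section we define the functions $\Phi_m$ and prove the Harnack inequality.

\subsection{Frames}
Let $E$ be a flat bundle of rank $r\geq1$ on a smooth affinoid $U$. A \emph{frame} consists of \'etale coordinates on $U$ and of finitely many generators $\lambda_l$ of $E^\vee(U)$. For $x\in U$, let $\Lambda_m(x)\subset E^\vee\otimes\sh(x)$ be the lattice generated by the elements
\begin{equation}\label{list}
\nabla^{[\alpha]}\lambda_l,\qquad |\alpha|\leq m.
\end{equation}
These elements compute Taylor coefficients: if $s$ is a formal horizontal section of $E$, then
\begin{equation}\label{taylor}
\partial^{[\alpha]}\langle\lambda_l,s\rangle=\langle\nabla^{[\alpha]}\lambda_l,s\rangle.
\end{equation}

For $1\leq j\leq r$, let $\|\cdot\|_x$ be the norm defined by the lattice $\bigwedge^j\Lambda_0(x)$, and put
$$\Phi^j_m(x)=\log\max\|\mu_1\wedge\dots\wedge\mu_j\|_x,$$
where the $\mu_k$ run through (\ref{list}). For $j=r$ we write
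$$\Phi_m(E,x)=\Phi^r_m(x)=\log[\Lambda_m(x):\Lambda_0(x)].$$
These functions do not change when the frame is restricted to an affinoid domain or pulled back by a finite \'etale map. The function $\Phi_m(E,x)$ is additive in direct sums, if one takes the union of the generators.

\begin{lemma}\label{frames}
{\rm (i)} There are finite sets $\mathcal F_m\subset\so(U)$ such that
$$\Phi_m^j(x)=\log\max_{f\in\mathcal F_m}|f(x)|+O_E(1).$$
If the $\lambda_l$ form a basis, this holds without the error term.

{\rm (ii)} For a second frame, we have $|\Phi^j_m-\Phi'^{\,j}_m|\leq cjm+O_E(1)$, where $c$ depends only on $U$ and on the two systems of coordinates.
\end{lemma}
\begin{proof}
For (i), choose generators $e_k$ of $\bigwedge^jE(U)$. The norm $\max_k|\langle\,\cdot\,,e_k\rangle(x)|$ is equivalent to $\|\cdot\|_x$, uniformly in $x$. Indeed, the pairings of the $e_k$ with the exterior products $\lambda_I$ of the $\lambda_l$ are bounded on $U$, and the identity of $\bigwedge^jE^\vee$ is an $\so(U)$-linear combination of the $\lambda_I\otimes e_k$. So we can take the functions $\langle\mu_1\wedge\dots\wedge\mu_j,e_k\rangle$. In the case of a basis, take for $(e_k)$ the basis dual to $(\lambda_I)$.

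For (ii), let $\so(U)^\circ$ be the ring of power-bounded functions. Choose a non-zero $\varpi\in\so_C$ such that each $\varpi\partial'_i$ preserves $\so(U)^\circ$ and is an $\so(U)^\circ$-linear combination of the $\partial_k$. This choice does not involve $E$. Let $M_m$ be the $\so(U)^\circ$-module generated by the $\nabla^\alpha\lambda_l$ with $|\alpha|\leq m$. The Leibniz rule gives $\varpi\nabla'_iM_m\subset M_{m+1}$.

Choose $\gamma\in C^*$ with $\gamma\lambda'_l\in M_0$ for all $l$. Since $p^{|\alpha|}/\alpha!\in\Z_p$, we get
$$\gamma(p\varpi)^m\Lambda'_m(x)\subset\Lambda_m(x)\qquad\text{for all }m\geq0\text{ and }x\in U.$$
The same holds with the frames exchanged. The case $m=0$ compares the two norms, and the general case then gives the claim.
\end{proof}

\subsection{The Harnack inequality}
An \emph{atlas} is a finite family of charts $(V_i,g_i)$ such that the $V_i^\circ$ cover $X$. Atlases exist by Lemma \ref{charts}, and any chart can be added to an atlas. Fix one. For a flat bundle $E$ on $X$, choose on each $V_i$ a frame with coordinates $g_i$. Let $\Phi^j_m(x)$ be the largest of the values given by the charts that contain $x$. By Lemma \ref{frames}(ii), applied on the affinoids $V_i\cap V_k$, these values differ by at most $cjm+O_E(1)$.

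\begin{theorem}\label{harnack}
For every non-empty open set $O\subset X$ there is a constant $c$, depending only on $O$ and on the atlas, such that for every flat bundle $E$ on $X$ and every $j\leq\rk E$,
$$\sup_X\Phi^j_m\leq\sup_O\Phi^j_m+cjm+O_E(1).$$
\end{theorem}
\begin{proof}
For a non-empty $Z\subset X$, put $\Delta(Z)=\sup_X\Phi^j_m-\sup_Z\Phi^j_m\geq0$. Let $\mathcal W$ be the finite set of connected components of the $V_i^\circ$. Let $W\in\mathcal W$, let $Z\subset W$ be compact and non-empty, and let $B\subset W$ be a ball. A ball contains a non-empty open subset of $X$. So Proposition \ref{two}, applied to each function in $\mathcal F_m$, gives
$$\sup_Z\Phi^j_m\leq\theta\sup_B\Phi^j_m+(1-\theta)\sup_X\Phi^j_m+cjm+O_E(1),$$
with $\theta>0$ independent of $E$, $j$ and $m$. In other words,
\begin{equation}\label{step}
\theta\,\Delta(B)\leq\Delta(Z)+cjm+O_E(1).
\end{equation}

By compactness, there is $\rho<1$ such that the $V_i(\rho)$ cover $X$. For a component $W$ of $V_i^\circ$, put $Z_W=W\cap V_i(\rho)$. Since $X$ is connected, we can fix, for each $W\in\mathcal W$, a chain $W=W_0,W_1,\dots,W_n$ in $\mathcal W$ and balls
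$$B_k\subset W_{k-1}\cap W_k\quad(1\leq k\leq n),\qquad B_{n+1}\subset W_n\cap O.$$
These are finitely many choices, and they do not involve $E$.

Given $E$, $j$ and $m$, we have $\Delta(Z_W)=0$ for some $W$. Apply (\ref{step}) to the pairs $(Z_W,B_1)$, $(B_1,B_2),\dots,(B_n,B_{n+1})$ in turn. We obtain $\Delta(O)\leq\Delta(B_{n+1})\leq cjm+O_E(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radii}]
Add $B$ and $B'$ to the atlas, and use bases as generators on them. By (\ref{taylor}), the function $\Phi^1_m$ of the chart $B$ is the logarithm of the largest Taylor coefficient of order $\leq m$ of a fundamental matrix of solutions. It is maximal at the Gauss point. So $-\log R_B(E)=\limsup_m\frac1m\sup_B\Phi^1_m$, and similarly for $B'$. Apply Theorem \ref{harnack} with $j=1$, to an open subset of $B$ and to one of $B'$. Then divide by $m$ and let $m\to\infty$.
\end{proof}

Let $(V,g)$ be a chart. By the inverse function theorem, $g$ splits over $\B(\sigma)$ for small $\sigma$, so that $V(\sigma)$ is a disjoint union of balls. For bundles on $\B$ we always use the coordinates $T$ and a basis.

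\begin{corollary}\label{push}
Let $(V,g)$ be a chart that splits over $\B(\sigma)$. There is a constant $c$ such that, for every flat bundle $E$ of rank $r$ on $X$, the flat bundle $F=g_*(E|_V)$ satisfies
$$\Phi_m(F,\eta_1)\leq\Phi_m(F,\eta_\sigma)+crm+O_E(1).$$
\end{corollary}
\begin{proof}
Add $V$ to the atlas, and let $n=\deg g$. Let $\widetilde V\to\B$ be a finite \'etale cover over which $V$ splits, and let $\pi_1,\dots,\pi_n:\widetilde V\to V$ be the resulting maps. The pullback of $F$ to $\widetilde V$ is $\bigoplus_k\pi_k^*E$. By Lemma \ref{frames}(ii) on $\widetilde V$, if $\tilde y\in\widetilde V$ lies over $y\in\B$, then
$$\Big|\Phi_m(F,y)-\sum_{k=1}^n\Phi_m(E,\pi_k\tilde y)\Big|\leq crm+O_E(1).$$
For $y=\eta_1$, each term of the sum is at most $\sup_X\Phi_m(E,\cdot)$. For $y=\eta_\sigma$, each $\pi_k\tilde y$ is the Gauss point of one of the balls that make up $V(\sigma)$. By Lemma \ref{frames} and Theorem \ref{harnack}, each term is then at least $\sup_X\Phi_m(E,\cdot)-crm-O_E(1)$.
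\end{proof}

\section{Local computations}
The goal of this section is to construct approximate splittings of extensions of flat bundles on the polydisc.

\subsection{The generic polydisc}
Let $\sk=\sh(\eta_1)$ be the completion of $C(T)$ for the Gauss norm, with valuation ring $\sk^\circ$. The operators $\partial^{[\alpha]}$ preserve $\sk^\circ$. Let $C'$ be a complete extension of $\sk$, and let $t\in\B(C')$ be the image of $T$. Let $\sa$ be the Fr\'echet algebra of analytic functions on the open polydisc $|T-t|<1$ over $C'$. Taylor expansion at $t$ is a ring homomorphism $\sk\to\sa$. It commutes with the $\partial_i$, it extends the restriction map on $\so(\B)$, and it sends $\sk^\circ$ to functions bounded by $1$.

In one variable, the argument below goes back to Robba \cite{Ro} and Dwork--Robba \cite{DR}.

\begin{proposition}\label{generic}
Let $M$ be a finite dimensional $\sk$-vector space with an integrable connection. The de Rham complex of $M\otimes_\sk\sa$ is exact in degrees $\geq1$.
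\end{proposition}
\begin{proof}
By the long exact sequence, we may assume that $M$ is simple. Then so is $M^\vee$. Fix a basis $(e_l)$ of $M$ and an index $i$. On coordinate vectors, $\nabla_i$ acts as $L=\partial_i+G$, for a matrix $G$ over $\sk$. Say that $M$ is \emph{$i$-bounded} if the $\nabla_i^{[k]}e_l$, $k\geq0$, form a bounded set.

This property passes to the dual. Indeed, by (\ref{taylor}), it says that the fundamental matrix $Y$ of solutions of $M^\vee$, along the $i$-th coordinate line through $t$, is analytic and bounded on the open unit disc. The function $\det Y$ solves a first order equation, so it has no zero and its absolute value is constant. Hence the fundamental matrix ${}^tY^{-1}$ of $M$ is bounded as well.

Let $\Lambda$ be the $\sk^\circ$-module generated by all the $\nabla_i^{[k]}e_l$. It is stable under the $\nabla_i^{[k]}$. Since the $\nabla_j$ commute with $\nabla_i$, there is $b$ such that $p^b\nabla_j\Lambda\subset\Lambda$ for all $j$. So the subspace $N=\bigcap_np^n\Lambda$ is stable under the connection, and it is $0$ or $M$. If $N=0$, the gauge of $\Lambda$ is a norm on $M$. All norms on $M$ are equivalent, so $M$ is $i$-bounded.

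Suppose first that $M$ is not $i$-bounded for some $i$. Then $N=M$, so $e_l\in p\Lambda$ for all $l$. Put $\sd=\sk[\partial_i]$, and call a matrix over $\sd$ \emph{small} if its entries lie in $\sum_kp\sk^\circ\partial_i^{[k]}$. The $\sd$-linear relations between the $e_l$ are generated by the rows of $\partial_i-{}^tG$. We therefore have
$$1-P_0=Q_0(\partial_i-{}^tG),$$
with $P_0$ small. Now transpose and apply the anti-involution of $\sd$ that fixes $\sk$ and sends $\partial_i$ to $-\partial_i$. This preserves smallness, by the Leibniz rule, and gives $1-P_1=LQ_1$ with $P_1$ small. The dual $M^\vee$ is not $i$-bounded either, and its matrix is $-{}^tG$. So we also have $1-P_2=Q_2L$ with $P_2$ small.

A small operator $P$ of order $n$ has norm at most $|p|\rho^{-n}$ on the polydisc $|T-t|\leq\rho$, and this is $<1$ for $\rho$ close to $1$. So $1-P$ is bijective over $\sa$. It follows that $\nabla_i$ is bijective on $M\otimes\sa$. The de Rham complex is the Koszul complex of $\nabla_1,\dots,\nabla_d$, so it is acyclic.

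Suppose now that $M$ is $i$-bounded for all $i$. The operators $\nabla^{[\alpha]}$ on $M$ are then uniformly bounded. The series $\sum_\alpha(t-T)^\alpha\nabla^{[\alpha]}e_l$ converge in $M\otimes\sa$ to horizontal sections with values $e_l$ at $t$. These form a basis, and we conclude by the Poincar\'e lemma for the open polydisc.
\end{proof}

\begin{corollary}\label{estimate}
Let $F$ be a flat bundle on $\B$. There is a constant $A$, depending on $F$, such that every $w\in F(\B_{C'})$ with $w(t)=0$ satisfies
$$|w|_{\{|T-t|\leq|p|\}}\leq A\,|\nabla w|_{\B_{C'}}.$$
\end{corollary}
\begin{proof}
Write $\|\cdot\|$ for the norm on the left. By Proposition \ref{generic}, $\nabla$ maps $F\otimes\sa$ onto the Fr\'echet space of closed $1$-forms. By the open mapping theorem, there is $w'\in F\otimes\sa$ with $\nabla w'=\nabla w$ and $\|w'\|\leq A_1|\nabla w|_{\B_{C'}}$, where $A_1$ does not depend on $w$. The section $w-w'$ is horizontal, with value $-w'(t)$ at $t$. On the finite dimensional space of horizontal sections, $s\mapsto|s(t)|$ is a norm. Hence $\|w-w'\|\leq A_2\|w'\|$.
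\end{proof}

\subsection{Approximate splittings}
Let $H$ be a finite dimensional $C$-vector space, with the maximum norm in a fixed basis. Consider an exact sequence of flat bundles on $\B$,
$$0\to F\to F'\to H\otimes\so\to0,$$
where $H\otimes\so$ has the trivial connection. Take a basis of $F'$ made of a basis of $F$ and of lifts of the basis of $H$, and use the dual bases as frames. The lattice $\Lambda'_m(x)$ of $F'$ surjects onto the lattice $\Lambda_m(x)$ of $F$. The kernel $N_m(x)$ is a lattice in $H^\vee\otimes\sh(x)$, and $N_0(x)$ is the standard one. So
\begin{equation}\label{index}
\log[N_m(x):N_0(x)]=\Phi_m(F',x)-\Phi_m(F,x).
\end{equation}

\begin{lemma}\label{additive}
We have $\Phi_m(F',\eta_1)\leq\Phi_m(F,\eta_1)+o(m)$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Take $C'=\sk$ in Proposition \ref{generic}. Each basis vector $\xi$ of $H$ lifts to a horizontal section $s$ of $F'\otimes\sa$. For $\mu\in N_m(\eta_1)$, we have $\langle\mu,\xi\rangle=\langle\mu,s(t)\rangle$. By (\ref{taylor}), this is a $\sk^\circ$-linear combination of Taylor coefficients of $s$ of order $\leq m$. These are bounded by $e^{o(m)}$, since $s$ converges on the open unit polydisc. We conclude by (\ref{index}).
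\end{proof}

\begin{proposition}\label{split}
Let $\sigma\leq\rho<1$, $b\geq0$ and $\varepsilon>0$. Assume that
$$\Phi_m(F,\eta_1)\leq\Phi_m(F,\eta_\sigma)+bm+O(1).$$
Then, for all large $m$, there are a subspace $H_m\subset H$ of codimension at most $(b+1)/\varepsilon$ and a linear map $s:H_m\to F'(\B)$ such that $s(\xi)$ lifts $\xi$ and
$$|s(\xi)|_{\B}\leq e^{\varepsilon m}|\xi|,\qquad|\nabla s(\xi)|_{\B(\rho)}\leq A\,e^{\varepsilon m}\rho^m|\xi|.$$
Here $A$ is independent of $m$. The estimates remain valid after extension of scalars.
\end{proposition}
\begin{proof}
By Lemma \ref{frames}(i) and the maximum principle, there is a $C$-point $x\in\B(\sigma)$, depending on $m$, with $\Phi_m(F,x)=\Phi_m(F,\eta_\sigma)$. For the same reason, $\Phi_m(F',x)\leq\Phi_m(F',\eta_1)$. So (\ref{index}) and Lemma \ref{additive} give, for large $m$,
$$\log[N_m(x):N_0(x)]\leq(b+1)m.$$

By the theory of elementary divisors over $\so_C$, there are an orthonormal basis $(\xi_k)$ of $H$ and elements $a_k\in\so_C$ such that $(a_k\xi_k)$ is a basis of the lattice dual to $N_m(x)$. We have $\sum_k\log|a_k|^{-1}\leq(b+1)m$. Let $H_m$ be spanned by the $\xi_k$ with $|a_k|^{-1}\leq e^{\varepsilon m}$. Its codimension is at most $(b+1)/\varepsilon$.

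The lattice dual to $\Lambda'_m(x)$ surjects onto the lattice dual to $N_m(x)$. So each $\xi_k\in H_m$ lifts to a vector $v_k$ in the fibre of $F'$ at $x$ with $|\langle\mu,v_k\rangle|\leq e^{\varepsilon m}$ for all $\mu\in\Lambda'_m(x)$. Let $s(\xi_k)$ be the Taylor polynomial of degree $m$, in the basis of $F'$, of the formal horizontal section through $v_k$. It lifts the constant section $\xi_k$. By (\ref{taylor}), its norm on $\B$ is at most $e^{\varepsilon m}$.

Let $A$ be the operator norm of $\nabla$ on $F'(\B)$. The form $\nabla s(\xi_k)$ has norm at most $Ae^{\varepsilon m}$ on $\B$ and vanishes to order at least $m$ at $x$. Since $x$ is a centre of $\B(\rho)$, its norm on $\B(\rho)$ is at most $Ae^{\varepsilon m}\rho^m$. Extend $s$ by linearity. As the $\xi_k$ are orthonormal, the estimates hold for all $\xi$, over any complete extension of $C$.
\end{proof}

\section{Global applications}
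\subsection{The first de Rham cohomology group}
We now prove Theorem \ref{main}.

\subsubsection{Geometric choices}
The following choices are made once and for all, independently of the flat bundle.

Fix an atlas $(V_i,g_i)_{i\in I}$ and radii $\sigma\leq\rho_0<\rho<1$ such that all the $g_i$ split over $\B(\sigma)$ and the affinoids $U_i=V_i(\rho_0)$ cover $X$. Let $c_0$ be a constant for which Corollary \ref{push} holds for all $i$.

For $i,j\in I$, the set $V_i(\rho)\cap V_j(\rho)$ is a neighbourhood of the compact set $U_{ij}=U_i\cap U_j$. By Lemma \ref{charts}, we can cover $U_{ij}$ by finitely many compact sets $Z_\nu$, $\nu\in J_{ij}$, such that
$$Z_\nu\subset W_\nu\subset V'_\nu\subset V_i(\rho)\cap V_j(\rho),$$
where $V'_\nu$ is a chart and $W_\nu$ is a connected component of $(V'_\nu)^\circ$. Let $J$ be the disjoint union of the $J_{ij}$. Choose a ball $B_\nu\subset W_\nu$ for each $\nu\in J$.

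Let $C'$ be the completed algebraic closure of $\sk$. Let $t_\nu\in B_\nu(C')$ be the point corresponding to $t\in\B(C')$, and let $O_\nu\subset B_{\nu,C'}$ be the open polydisc of radius $|p|$ around it. By Lemma \ref{connected}(i), Proposition \ref{two} applies over $C'$ to $Z_{\nu,C'}$ and $O_\nu$. Let $\theta>0$ be an exponent that works for all $\nu$. Finally, choose $\varepsilon>0$ such that
\begin{equation}\label{epsilon}
e^{\varepsilon}\rho^{\theta}<1.
\end{equation}
We will show that $c(X)$ can be any integer at least equal to $|I|(c_0+1)/\varepsilon+|J|$.

\subsubsection{The universal extension}
Let $E$ be a flat bundle of rank $r\geq1$, and let $H=H^1_{\dr}(X,E)$. By Kiehl's finiteness theorem for coherent cohomology \cite{Ki}, $H$ is finite dimensional, and its formation commutes with extension of scalars. Fix a basis of $H$. Since $H$ classifies extensions of $\so_X$ by $E$, there is an exact sequence of flat bundles
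$$0\to E\to E'\to H\otimes\so_X\to0$$
whose connecting map $H\to H^1_{\dr}(X,E)$ is the identity. In particular, every horizontal section of $E'$ on $X_{C'}$ maps to zero in $H_{C'}$.

Fix Banach norms on the modules of sections over the finitely many affinoids introduced above. From now on, $A$ denotes constants that may depend on $E$ but not on $m$. Consider the first differential of the \v Cech--de Rham complex of $E'$ over $C'$:
$$\delta:\prod_iE'(U_{i,C'})\to\prod_i(E'\otimes\Omega^1)(U_{i,C'})\times\prod_{i,j}E'(U_{ij,C'}),$$
$$\delta\big((s_i)_i\big)=\big((\nabla s_i)_i,\ (s_i-s_j)_{i,j}\big).$$
Its image has finite codimension in the Banach space of cocycles, so it is closed. Hence the distance from $s$ to the kernel of $\delta$ is at most $A|\delta s|$. This kernel maps to zero in $H\otimes\so$. It follows that
\begin{equation}\label{closed}
|\xi|\leq A\,|\delta s|\qquad\text{whenever all the $s_i$ lift the same $\xi\in H_{C'}$.}
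\end{equation}

\subsubsection{End of the proof}
Suppose that $\dim H>\big(|I|(c_0+1)/\varepsilon+|J|\big)r$. Push the universal extension forward by $g_i$, and pull it back along $H\otimes\so_\B\to H\otimes g_{i*}\so_{V_i}$. This gives an extension of $H\otimes\so_\B$ by $g_{i*}E$, contained in $g_{i*}E'$. By Corollary \ref{push}, it satisfies the hypothesis of Proposition \ref{split} with $b=c_0r$.

So, for all large $m$, we have subspaces $H_{i,m}\subset H_{C'}$ of codimension at most $(c_0+1)r/\varepsilon$, and linear maps $s_i:H_{i,m}\to E'(V_{i,C'})$, such that $s_i(\xi)$ lifts $\xi$ and
\begin{equation}\label{bounds}
|s_i(\xi)|_{V_i}\leq Ae^{\varepsilon m}|\xi|,\qquad|\nabla s_i(\xi)|_{V_i(\rho)}\leq Ae^{\varepsilon m}\rho^m|\xi|.
\end{equation}
For $\xi\in\bigcap_iH_{i,m}$, the difference $w_{ij}=s_i(\xi)-s_j(\xi)$ is a section of $E$. The equations
$$w_{ij}(t_\nu)=0,\qquad i,j\in I,\quad\nu\in J_{ij},$$
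therefore impose at most $|J|r$ linear conditions on $\xi$. By our assumption on $\dim H$, they have a solution $\xi$ with $|\xi|=1$. It depends on $m$.

Let $\nu\in J_{ij}$. By (\ref{bounds}), $w_{ij}$ is bounded by $Ae^{\varepsilon m}$ on $V'_\nu$, and $\nabla w_{ij}$ is bounded by $Ae^{\varepsilon m}\rho^m$ on $B_\nu$. By Corollary \ref{estimate}, applied to $E|_{B_\nu}$, the section $w_{ij}$ is bounded by $Ae^{\varepsilon m}\rho^m$ on $O_\nu$. Apply Proposition \ref{two} to the functions $\langle\lambda,w_{ij}\rangle$, where $\lambda$ runs through fixed generators of $E^\vee(V_i\cap V_j)$. They are bounded by $Ae^{\varepsilon m}\rho^{\theta m}$ on $Z_\nu$. As the $Z_\nu$ cover $U_{ij}$, we get
$$|w_{ij}|_{U_{ij}}\leq Ae^{\varepsilon m}\rho^{\theta m}.$$
Together with (\ref{bounds}) and (\ref{closed}), this gives $1=|\xi|\leq A(e^\varepsilon\rho^\theta)^m$ for all large $m$. This contradicts (\ref{epsilon}) and proves Theorem \ref{main}.\qed

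\subsection{Differential Galois groups}
\begin{proof}[Proof of Corollary \ref{galois}]
For (i), write $G=U\rtimes L$, with $U$ the unipotent radical and $L$ reductive, so that $L/L^\circ=G/G^\circ$. Three elements generate a dense subgroup of $L^\circ$: one that generates a dense subgroup of a maximal torus, and a regular unipotent element in each of two opposite Borel subgroups containing this torus. So $n+3$ elements generate a dense subgroup of $L$.

Let $M$ be an irreducible representation of $L$, and let $E_M$ be the corresponding flat bundle. Since $U$ acts trivially on $M$, and since representations of $G$ form a full subcategory of flat bundles, we have injections
$$\Hom_L(U^{\rm ab},M)\hookrightarrow\Ext^1_G(C,M)\hookrightarrow H^1_{\dr}(X,E_M).$$
By Theorem \ref{main}, the multiplicity of $M$ in $U^{\rm ab}$ is at most $c(X)\dim M$. A finite sum $\bigoplus M^{\dim M}$ over distinct irreducible representations is a cyclic module. So $U^{\rm ab}$ is generated by $c(X)$ vectors as a representation of $L$.

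Lift these vectors to $U$, and let $G'$ be the closed subgroup generated by $L$ and the lifts. The image of $G'\cap U$ in $U^{\rm ab}$ is a closed subgroup, hence a vector subspace, and it is stable under $L$. So it is all of $U^{\rm ab}$. Since $U$ is nilpotent, $G'$ contains $U$, and $G'=G$.

For (ii), the algebra of functions on $G/G^\circ$ corresponds to a commutative algebra in flat bundles. Its discriminant is horizontal and is non-zero at the base point, so it defines a finite \'etale cover of $X$. This cover is a $G/G^\circ$-torsor. It is connected, because the only horizontal sections of the algebra are the constants. So $G/G^\circ$ is a quotient of $\pi_1^{\eet}(X)$.

If its order is prime to $p$, the cover is tame. By \cite[Th.~B]{AHLS}, the tame fundamental group of a connected quasi-compact and quasi-separated rigid space over an algebraically closed field is topologically finitely generated. This bounds $n$.
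\end{proof}

\subsection{\'Etale cohomology}
\begin{proof}[Proof of Corollary \ref{etale}]
For (i), apply Theorem \ref{main} to the direct image of $\so_Y$. For (ii), let $E_K$ be the flat bundle on $X_K$ associated to $\mathbb L$. It has the same rank as $\mathbb L$, and \cite[Th.~8.4]{Sch} gives an isomorphism
$$H^1_{\eet}(X,\mathbb L)\otimes_{\Z_p}B_{\dr}\simeq H^1_{\dr}(X_K,E_K)\otimes_KB_{\dr}.$$
Apply Theorem \ref{main} to the pullback of $E_K$ to $X$.
\end{proof}

\end{document}
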